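# Ooguri–Vafa necks and Taub–NUT bubbles in large complex structure limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the geometry of the Calabi–Yau metrics near the generic singular fibers of the standard maximal degeneration of hypersurfaces in projective space, in every dimension. Transverse to the codimension two stratum of the discriminant, the metric forms an Ooguri–Vafa neck. At its center, the product of the Taub–NUT space with a flat space bubbles off. We find the rate at which the curvature blows up, and show that these bubbles carry asymptotically all of the $L^2$ curvature. The proof uses no gluing construction.

## 1. Introduction

### 1.1. Background and main results

Let $n\ge2$, let $F$ be a homogeneous polynomial of degree $n+2$, and consider
$$X_t=\{Z_0Z_1\cdots Z_{n+1}+tF(Z)=0\}\subset\mathbb{CP}^{n+1}.$$
We assume that $F$ is general, so that:

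1. $X_t$ is smooth for $0<|t|\ll1$;
2. on every coordinate linear subspace, $F$ is non-zero and cuts out a smooth hypersurface.

For $n=3$ this is the large complex structure limit of the quintic. Put $T=\log|t|^{-1}$. Let $\omega_t$ be the Calabi–Yau metric in the class $2\pi T\,c_1(\mathcal O(1))$, with Riemannian metric $g_t$. In this normalization the diameter is of order $T$ and the generic SYZ torus has size of order one.

On a region of almost full volume, $\omega_t$ is known to be close to a semi-flat metric. This is due to Li [Li2] for the Fermat family and to Hultgren–Jonsson–Mazzon–McCleerey [HJMM] for the families above. For arbitrary maximal degenerations see Li [Li4] and Blum–Liu [BL]. These results leave out the region where the curvature concentrates.

**Problem 1.1.** What is the geometry of $(X_t,\omega_t)$ near the singular fibers of the SYZ fibration?

For K3 surfaces, Gross–Wilson [GW] answered this by gluing in the Ooguri–Vafa metric [OV]. In higher dimensions, Sun–Zhang [SZ] gave a complete answer to the analogous question for a degeneration with one dimensional skeleton, again by gluing. For maximal degenerations, local models were proposed by Zharkov [Zh] and constructed by Li [Li1]; see also Ma [Ma]. To our knowledge, for $n\ge3$ no such model has been shown to occur in the metrics $\omega_t$.

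To state the results, normalize $\max|Z_i|=1$ and put $\ell_i=T^{-1}\log|Z_i|$. The essential skeleton is
$$\Sigma=\Big\{\ell\in\mathbb R^{n+2}:\ \max\ell_i=0,\ \sum\ell_i=-1\Big\}.$$
On $X_t$ we have $\sum\ell_i\le-1+O(T^{-1})$. Define a continuous map $\mathcal F:X_t\to\Sigma$ as follows.

- If $\sum\ell_i\le-1$, put $\mathcal F_i=\max(\ell_i,-s)$, with $s>0$ chosen so that $\sum\mathcal F_i=-1$.
- Otherwise put $\mathcal F=\ell/|\sum\ell_i|$.

The *discriminant* $\Gamma\subset\Sigma$ is the set where both the largest and the smallest coordinate are repeated. Its top stratum $\Gamma^\circ$, where each occurs exactly twice, has dimension $m:=n-2$. Finally put
$$H=\bigcup_{j<k}\{Z_j=Z_k=F=0\}\subset X_t .$$

**Theorem 1.2.** *Let $t_i\to0$, and let $p_i\in H\subset X_{t_i}$ satisfy $\mathcal F(p_i)\to q\in\Gamma^\circ$. After passing to a subsequence, there is $\kappa\in(0,\infty)$ such that the following hold.*

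1. *(Deepest bubble) The spaces $(X_{t_i},(\kappa\log T)\,g_{t_i},p_i)$ converge in the pointed $C^\infty$ topology to $\mathbb C^2_{TN}\times\mathbb C^{n-2}$. Here $\mathbb C^2_{TN}$ is the Taub–NUT space with potential $1+\frac1{2r}$.*

2. *(Ooguri–Vafa neck) On a ball $B(p_i,cT)$ there is a holomorphic circle action with fixed set $H$, which preserves the Kähler potential up to $O(|t|^c)$. There is an invariant map $\mathbf x$ to the flat space $\mathbb R^2\times S^1$, with circle of length $(n+2)/\kappa$, sending $H$ to $n+2$ points. Suppose $d(x_i,p_i)=o(T)$, and let $r_i$ be the distance from $\mathbf x(x_i)$ to these points. Then the orbit of $x_i$ has length $2\pi V_i^{-1/2}$, where*
$$V_i=(1+o(1))\Big(\frac1{2r_i}+\kappa\log\frac{T}{1+r_i}\Big).\tag{1.1}$$

3. *(Curvature estimate) If $d(x_i,p_i)=o(T)$ and $d(x_i,H)^2\log T\to\infty$, then $d(x_i,H)^2|\mathrm{Rm}|(x_i)\to0$. If $1\le R_i=o(T)$, then*
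$$C^{-1}\log T\le\sup_{B(p_i,R_i)}|\mathrm{Rm}|\le C\log T .$$

Proposition 5.4 gives the smooth limit of the metric at each intermediate scale. The second theorem shows that these bubbles account for all of the curvature energy. We normalize $|\mathrm{Rm}|$ so that $c_2(\omega_t)\wedge\omega_t^{m}/m!=\frac1{8\pi^2}|\mathrm{Rm}|^2\,d\mathrm{vol}$.

**Theorem 1.3** (Energy identity). *As $t\to0$, the measures $T^{-m}\mathcal F_*\big(\frac1{8\pi^2}|\mathrm{Rm}|^2d\mathrm{vol}\big)$ converge weakly to the explicit measure (6.4), which is carried by $\Gamma^\circ$. Moreover,*
$$\lim_{\Lambda\to\infty}\ \limsup_{t\to0}\ \frac{\int_{\{d(\cdot,H)\ge\Lambda/\sqrt{\log T}\}}|\mathrm{Rm}|^2}{\int_{X_t}|\mathrm{Rm}|^2}=0 .$$

**Remark 1.4.** If the diameter is rescaled to one, the curvature near $q$ blows up like $T^2\log T$. This is the Gross–Wilson rate, and it does not depend on the dimension.

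**Remark 1.5.** For the quintic, $\Gamma$ is a trivalent graph and $\Gamma^\circ$ is the union of its open edges. We do not describe the metric at the vertices, or at the lower strata in general. Theorem 1.3 shows only that they carry no energy.

### 1.2. Outline of the proof of the main theorem

The metric $\omega_t$ enters the proof only through the uniform convergence of its potential and a diameter bound. There are four steps.

First, we show that a geodesic ball of radius $cT$ about $p_i$ lies in a chart $\{uv=P(w)\}\times(\mathbb C^*)^{m}$. The holomorphic 1-forms and vector fields of this chart are then uniformly bounded.

Second, we use the subharmonicity of their norms to show that the metric splits off a flat $\mathbb C^m$ *pointwise*, with a small error, on a ball of radius $\delta T$. The same splitting therefore holds at all smaller scales.

Third, we reduce by the circle action. In [SZ] this reduction leads to the non-linear Gibbons–Hawking equation. Here the pointwise splitting turns it into a *linear* equation on each transversal slice, with an error which is small in total variation. This controls the potential at every scale, and Savin's theorem gives smooth convergence.

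Finally, an iteration shows that the splitting error decays like a power of the scale. This yields the logarithm in (1.1). Theorem 1.3 then follows by comparison with $c_2(X_t)$.

### 1.3. Organization of the paper

Section 2 collects the results that we quote and studies $\mathcal F$. Sections 3, 4 and 5 carry out the first three steps. Section 6 proves the theorems, and Section 7 discusses what remains open.

## 2. The limit potential and the map to the skeleton

We write $dd^c=2\sqrt{-1}\partial\bar\partial$. The constants $c,C>0$ are independent of $t$ and may change from line to line. A barred integral, written $\mathrm{avg}$, denotes a mean value.

### 2.1. Analytic tools

We use the following standard facts on Ricci-flat manifolds; see [PL, SC, CC]. Besides volume comparison, the Poincaré inequality and the Cheeger–Colding cut-off functions, we need:

- **(Gradient estimate)** $\sup_{B_\rho}|\nabla f|\le C(\rho^{-1}\sup_{B_{2\rho}}|f|+\rho\sup_{B_{2\rho}}|\Delta f|)$.
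- **(Mean value inequality)** If $f\ge0$ is subharmonic, then $\sup_{B_{\rho/2}}f\le C\,\mathrm{avg}_{B_\rho}f$.
- **(Weak Harnack inequality)** If $f\ge0$ and $\Delta f\le A$ on $B_{8\rho}$, with $A\ge0$, then $\mathrm{avg}_{B_{2\rho}}f\le C(\inf_{B_\rho}f+A\rho^2)$.
- **(Bochner formula)** In the Kähler case, $\Delta|S|^2=2|\nabla S|^2$ for every holomorphic tensor $S$.

We also use Savin's theorem [Sa] in the following form. Let $\phi_i,\phi_\infty$ be smooth strictly plurisubharmonic functions on a ball in $\mathbb C^n$. If $\phi_i\to\phi_\infty$ uniformly and the Monge–Ampère densities converge smoothly, then $\phi_i\to\phi_\infty$ in $C^\infty_{loc}$. Its use in the SYZ setting goes back to [Li2].

### 2.2. The limit potential

Write $\omega_t=dd^c\phi$, where $\phi$ is defined on the cone over $X_t$ and $\phi(\lambda Z)=\phi(Z)+T\log|\lambda|$. Put
$$\Sigma^\vee=\Big\{\nu\in\mathbb R^{n+2}:\min\nu_i=0,\ \sum\nu_i=1\Big\}.$$

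**Theorem 2.1.** *There is a continuous, permutation invariant function $\Phi^*$ on $\Sigma^\vee$ such that $\Phi(\ell)=\max_{\nu\in\Sigma^\vee}(\langle\nu,\ell\rangle-\Phi^*(\nu))$ has the following properties.*

1. *([AHJMM]) For $\ell\in\Sigma$ the maximum is attained at a unique point $G(\ell)$, and $G:\Sigma\to\Sigma^\vee$ is a homeomorphism.*
2. *([HJMM], [Li3, Theorem 1.2]) After adding a constant to $\phi$, we have $\sup_{X_t}|T^{-2}\phi-\Phi\circ\ell|\to0$.*

*Moreover, $\mathrm{diam}(X_t,g_t)\le CT$ by [LT]. If $\Omega$ is the Poincaré residue, then $\omega_t^n=c_t(\sqrt{-1})^{n^2}\Omega\wedge\bar\Omega$ with $C^{-1}\le c_t\le C$ by [BJ].*

Here $\Phi$ solves the optimal transport problem between the Lebesgue measures on $\Sigma$ and $\Sigma^\vee$. In (2), [HJMM] identifies the non-Archimedean Calabi–Yau metric with the toric metric of $\Phi$, and [Li3] proves uniform convergence to it. We use the convention $0\cdot(-\infty)=0$.

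By uniqueness, $G$ commutes with permutations. Swapping two coordinates shows that $\ell_j>\ell_k$ implies $G_j\ge G_k$. Hence $G(\ell)$ has the same ordering of coordinates as $\ell$. In particular, it vanishes exactly at the indices where $\ell$ is smallest. For $a,a'\in\Sigma$ put
$$D(a,a')=\Phi(a')+\Phi^*(G(a))-\langle G(a),a'\rangle .$$
This function is continuous, and it is positive off the diagonal.

**Lemma 2.2.** *Uniformly on $X_t$ we have $\Phi\circ\ell=\Phi\circ\mathcal F+o(1)$. For $a\in\Sigma$, the function*
$$f_a=T^{-2}\phi+\Phi^*(G(a))-\langle G(a),\ell\rangle$$
*satisfies $f_a\ge D(a,\mathcal F)-o(1)$ and $f_{\mathcal F(x)}(x)=o(1)$, uniformly in $a$ and $x$.*

*Proof.* If $\sum\ell_i>-1$, then $|\ell-\mathcal F|=O(T^{-1})$. Otherwise $\ell\le\mathcal F$, with strict inequality only at indices where $\mathcal F$ is smallest. So $\langle\nu,\ell\rangle\le\langle\nu,\mathcal F\rangle$ for all $\nu\in\Sigma^\vee$, with equality for $\nu=G(\mathcal F)$. In both cases the claims follow from Theorem 2.1(2). ∎

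**Proposition 2.3.** *For every small $\epsilon>0$ there is $r_\epsilon>0$ such that the following hold for $r\le r_\epsilon$, all small $t$ and all $x\in X_t$.*

1. *$|\mathcal F-\mathcal F(x)|\le\epsilon$ on all but a proportion $\epsilon$ of $B(x,rT)$.*
2. *$|\mathcal F-\mathcal F(x)|\le2\epsilon$ on all of $B(x,r_\epsilon T/2)$.*

*Proof.* Since $-\log|Z_i|$ is superharmonic, $\Delta f_a\le CT^{-2}$. Apply the weak Harnack inequality to $f_{\mathcal F(x)}+o(1)\ge0$. It gives
$$\mathrm{avg}_{B(x,rT)}D(\mathcal F(x),\mathcal F)\le Cr^2+o(1),$$
which implies (1). If $d(x,x')\le r_\epsilon T/2$, the balls of radius $r_\epsilon T$ about $x$ and $x'$ overlap in a definite proportion. So some point is good for both balls, and (2) follows. ∎

## 3. A local model with torus symmetry

From now on we fix $t_i,p_i,q$ as in Theorem 1.2. We pass to subsequences freely and usually drop the index $i$. After a permutation,
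$$q=(0,0,-q_1,\dots,-q_m,-q_*,-q_*),\qquad0<q_j<q_* .$$

### 3.1. Holomorphic normal form

Set $Z_0=1$ and
$$w=Z_1,\quad y_j=e^{q_jT}Z_{j+1},\quad u=e^{q_*T}Z_n,\quad v=-t^{-1}e^{-q_*T}Z_1\cdots Z_{n-1}Z_{n+1}.$$
Let $U_\delta$ be the region
$$|\log|w||<\delta T,\qquad|\log|y_j||<\delta T,\qquad|u|,|v|<e^{(n+4)\delta T}.$$
Fix $\delta$ small. On $U_{4\delta}$ the equation of $X_t$ reads $uv=P(w)+E$, where $E=O(e^{-cT})$ and $P(w)=F(1,w,0,\dots,0)$. We may take $\delta\ll c$. The polynomial $P$ has $n+2$ simple non-zero roots. Put
$$M=\{uv=P(w)\}\cap U_{2\delta},\qquad\Omega_0=\frac{dw}w\wedge\bigwedge_j\frac{dy_j}{y_j}\wedge\frac{du}u .$$

**Lemma 3.1.** *There is a holomorphic embedding $M\to X_t$, within $O(e^{-cT})$ of the identity, whose image contains $X_t\cap U_\delta$. It identifies $H$ with $\{u=v=0\}$. It identifies $\Omega$ with $\pm e^k\Omega_0$, where $k$ is holomorphic and $k=O(e^{-cT})$.*

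*Proof.* Choose polynomials $R_1,R_2$ with $R_1P-R_2P'=1$, and let $Y=R_1(w)u\partial_u+R_2(w)\partial_w$. Put $F_s=uv-P-sE$ for $s\in[0,1]$. On $\{F_s=0\}$ we have $YF_s=1+O(e^{-cT})$.

The flow of the time dependent field $EY/(YF_s)$ carries $\{F_0=0\}$ to $\{F_s=0\}$ and preserves $\{u=v=0\}$. It is $O(e^{-cT})$-close to the identity, and so are its derivatives by the Cauchy estimates.

Up to sign, $\Omega_0$ and $\Omega$ are the residues of $d\log w\wedge d\log y\wedge du\wedge dv/F_s$ for $s=0$ and $s=1$. Since $|dF_s|\ge e^{-C\delta T}$ on $\{F_s=0\}$, the last claim follows. ∎

We identify $M$ with its image. On $M$ the potential satisfies $|\phi|\le CT^2$. From the definition of $\mathcal F$,
$$\mathcal F(x_i)\to q\iff x_i\in M\ \text{ and }\ \log|w|,\ \log|y_j|,\ \log^+|u|,\ \log^+|v|\ \text{ are }o(T)\text{ at }x_i.\tag{3.1}$$

**Lemma 3.2.** *$\mathcal F(x_i)\to q$ if and only if $d(x_i,p_i)=o(T)$.*

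*Proof.* One direction is Proposition 2.3(2). For the other we use a length estimate in the spirit of [LT].

Write $(\log w,\log y,\log u)=TX+\sqrt{-1}\theta$, and consider the box where all $|X_j|<\delta$. Let $h=T^{-1}d(p,\cdot)$. Let $\bar h$ and $\psi$ be the averages over $\theta$ of $h$ and $T^{-2}\phi$. The function $\psi$ is convex and bounded.

For $e\in\mathbb R^n$, both $(\partial_{X,e}h)^2$ and $T^2(\partial_{\theta,e}h)^2$ are bounded by a function whose $\theta$-average is $\partial_e^2\psi$. Hence $h-\bar h\to0$ in $L^2_{loc}$, and $(\partial_e\bar h)^2\le\partial_e^2\psi$. Integrating along segments in the half box gives
$$|\bar h(X)-\bar h(X')|^2\le C|X-X'| .$$

Now let $\mathcal F(x_i)\to q$. Fix $\epsilon$, and $r\le\min(r_\epsilon,\epsilon)$. By Proposition 2.3(1) and volume comparison, each of $B(p,rT)$ and $B(x_i,rT)$ contains a set of volume at least $c(r)T^n$ on which $|\mathcal F-q|\le2\epsilon$.

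The part of $M$ where $|P(w)|\le e^{-\epsilon T}$ has volume $o(T^n)$. Outside it, both sets lie in $\{|X|\le\epsilon'\}$ by (3.1), where $\epsilon'\to0$ as $\epsilon\to0$. Therefore $h(x_i)\le2r+C\sqrt{\epsilon'}+o(1)$. ∎

### 3.2. Bounds for the holomorphic frames

On $M$ we have the holomorphic 1-forms and the commuting holomorphic vector fields
$$\beta=\frac{dw}w,\quad\alpha_j=\frac{dy_j}{y_j},\qquad\xi=u\partial_u-v\partial_v,\quad\xi_j=y_j\partial_{y_j}.$$
The only non-zero pairings are $\alpha_j(\xi_j)=1$. Each vector field generates a circle action which preserves $\Omega_0$. We also have
$$\iota_\xi\Omega_0=\pm\beta\wedge\alpha_1\wedge\dots\wedge\alpha_m,\qquad\beta=\pm\iota_{\xi_1}\cdots\iota_{\xi_m}\iota_\xi\Omega_0.\tag{3.2}$$
Write $B_r=B(p,rT)$. By Proposition 2.3 and (3.1), we can fix $r_0>0$ with $B_{8r_0}\subset U_{\delta/2}$.

**Lemma 3.3.** *On $B_{4r_0}$ the norms of $\beta,\alpha_j,\xi,\xi_j$ are at most $C$. Moreover $C^{-1}|\xi|\le|\beta|\le C|\xi|$.*

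*Proof.* The functions $\log|w|$ and $\log|y_j|$ are harmonic and $O(T)$. So the gradient estimate bounds $\beta$ and $\alpha_j$.

Let $S$ be one of the vector fields. Then $|S|^2$ is a constant multiple of $S\bar S\phi$. Let $\chi$ be a product of cut-off functions of $T^{-1}\log|w|$, $T^{-1}\log|y_j|$, $T^{-1}\log|u|$ and $T^{-1}\log|v|$, equal to $1$ on $U_\delta$ and supported in $U_{2\delta}$. Then $|S\bar S\chi|\le CT^{-2}$. The measure $|\Omega_0|^2$ is invariant under $S$, so
$$\int\chi\,S\bar S\phi\,|\Omega_0|^2=\int\phi\,S\bar S\chi\,|\Omega_0|^2\le CT^n .$$
Since $\mathrm{Vol}(B_{r_0})\ge cT^n$ and $|S|^2$ is subharmonic, the mean value inequality bounds $S$. The last claim follows from (3.2). ∎

**Lemma 3.4.** *Let $h$ be the derivative of $\phi$ along one of the circle actions. Then $|h|+|\nabla h|=O(e^{-cT})$ on $B_{2r_0}$, and $\int_{B_{r_0}}|\nabla^2h|^2=O(e^{-cT})$.*

*Proof.* Differentiate the Monge–Ampère equation along the corresponding field $S$. This shows that $\Delta(S\phi)$ is a constant multiple of $Sk$. Hence
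$$\Delta(S\phi)=O(e^{-cT}).\tag{3.3}$$
The gradient estimate gives $|\nabla\phi|\le CT$, so $|h|\le CT$.

Each orbit has length at most $C$ and contains a zero of $h$. Use the gradient estimate on balls of a large fixed radius $L$. It gives
$$\sup_{B(p,R)}|h|\le\tfrac12\sup_{B(p,R+3L)}|h|+Ce^{-cT}.$$
Iterating $cT$ times proves the bound on $h$. The other two bounds follow from the gradient estimate and the Bochner formula. ∎

## 4. Splitting along the discriminant

For $b,b'\in\mathbb C^m$, put $\hat\alpha_j=\alpha_j+b_j\beta$ and $\hat\xi_j=\xi_j+b_j'\xi$. These still satisfy $\hat\alpha_j(\hat\xi_l)=\delta_{jl}$.

Let $Q$ be a constant Hermitian form on $\mathbb C^m$ with $C^{-1}\le Q\le C$. We call $(b,b',Q)$ *$\eta$-adapted* on a set if, at each of its points,
$$|\langle e,S\rangle-Q(\hat\alpha(e),\hat\alpha(S))|\le\eta|e||S|\qquad\text{for all }e\in T^{1,0},\ S\in\mathrm{span}(\hat\xi_j).$$
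Up to a relative error $C\eta$, this says that the metric is the orthogonal sum of its restriction to $\ker\hat\alpha$ and the constant form $Q$.

**Proposition 4.1.** *For every $\eta>0$ there are $\delta_\eta,C_\eta>0$ with the following property. For large $i$, there is an $\eta$-adapted triple on $B_{\delta_\eta}$ with $|b|+|b'|\le C_\eta$.*

*Proof.* We may assume that the suprema of $|\alpha_j|$, $|\xi_j|$ and $|\xi|$ over $B_r$ converge for each dyadic $r$. Fix a small $\epsilon>0$. We write $\Psi$ for any quantity with $\lim_{r\to0}\limsup_i\Psi=0$.

**Step 1. The tangential frames are almost parallel.** The argument is that of [CCM]. Let $S$ be $\alpha_j$ or $\xi_j$. The limiting suprema of $|S|^2$ are monotone in $r$, so they converge as $r\to0$.

The function $\sup_{B_{8r}}|S|^2-|S|^2$ is non-negative and superharmonic, and its infimum on $B_r$ is $\Psi$. The weak Harnack inequality and the Bochner formula give
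$$(rT)^2\,\mathrm{avg}_{B_r}|\nabla S|^2=\Psi.\tag{4.1}$$
By the Poincaré inequality, the Gram matrices of $(\alpha_j)$ and $(\xi_j)$ are $\Psi$-close to constants in mean. They are bounded above by Lemma 3.3, and bounded below by duality.

Let $Y_j$ be the orthogonal projection of $\xi_j$ to $\bigcap_l\ker\alpha_l$. The Gram matrix of $(Y_j)$ is the difference between that of $(\xi_j)$ and the dual of that of $(\alpha_j)$. So $\sum|Y_j|^2$ is also $\Psi$-close in mean to a constant $D_0$.

**Step 2. A doubling scale for $\xi$.** Put $s(r)=\lim_i\sup_{B_r}|\xi|$. By Lemma 3.3, $\log|w|$ varies by at most $C(s(r)+o(1))rT$ on $B_r$. The volume formula then gives $\mathrm{Vol}(B_r)\le C(rs(r)+o(1))T^n$.

On the other hand $\mathrm{Vol}(B_r)\ge cr^{2n}T^n$. Hence $s(r)\ge cr^{2n}$. It follows that there are arbitrarily small dyadic $r$ with
$$s(4r)\le8^{2n+1}s(r/2).\tag{4.2}$$
We consider only such $r$, and write $s=s(4r)$.

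**Step 3. If $D_0\ge\epsilon$, then $\xi/s$ and $\beta/s$ are almost parallel.** Let $N=\nabla\xi$, an endomorphism of $T^{1,0}$. Up to a constant, $N$ is the complex Hessian of $\xi\phi$. By Lemma 3.4 and (3.3), $N=N_0+N_1$, where $N_0$ is Hermitian and trace-free and $N_1$ is exponentially small in $L^2$.

From $[\xi,\xi_j]=0$ and $\alpha_j(\xi)=0$ we get
$$N\xi_j=\nabla_\xi\xi_j,\qquad\alpha_j(Ne)=-(\nabla_e\alpha_j)(\xi).$$
Put $\mathcal E=|\xi|\sum_j(|\nabla\alpha_j|+|\nabla\xi_j|)+|N_1|$. Since $N_0$ is Hermitian, it maps each $\xi_j$ and the metric dual of each $\alpha_j$ to a vector of length $O(\mathcal E)$. The same is then true of each $Y_j$.

Outside a proportion $\Psi$ of $B_r$, some $Y_j$ has length at least $c\sqrt\epsilon$. At such a point, $Y_j$ and the duals of the $\alpha_l$ span an $(n-1)$-dimensional subspace on which $N_0=O_\epsilon(\mathcal E)$. A trace-free Hermitian endomorphism is controlled by its restriction to a hyperplane. So $|N|\le C_\epsilon\mathcal E$ there.

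On the remaining set, use the bound $(rT)^2\,\mathrm{avg}_{B_r}|N|^2\le Cs^2$ from the Bochner formula. Together with (4.1), this gives
$$rT\,\mathrm{avg}_{B_r}|\nabla\xi|=s\Psi .$$
By (3.2), the same holds for $\beta$. Thus the Gram matrices of $(\xi/s,\xi_j)$ and $(\beta/s,\alpha_j)$ are $\Psi$-close to constants in mean. By (4.2) and the mean value inequality, the constants approximating $|\xi/s|^2$ and $|\beta/s|^2$ are at least $c$.

**Step 4. Choice of $b$ and $b'$.** If $D_0<\epsilon$, take $b=b'=0$.

Otherwise choose $b,b'=O(1/s)$ so that $\langle\hat\xi_j,\xi\rangle$ and $\langle\hat\alpha_j,\beta\rangle$ have mean zero. At a point where these inner products vanish, we have the orthogonal decomposition $\ker\beta=\mathbb C\xi\oplus\mathrm{span}(\hat\xi_j)$. The metric dual of $\hat\alpha_j$ lies in $\ker\beta$ and is orthogonal to $\xi$, so it lies in $\mathrm{span}(\hat\xi_l)$. The two Gram matrices are then exactly dual.

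In both cases, the Gram matrices of $(\hat\xi_j)$ and $(\hat\alpha_j)$ are within $C\epsilon+\Psi$ in mean of a constant form $Q$ and its dual. Make dual constant linear changes so that $Q$ is the identity.

The functions $(|\hat\xi_j|^2-1)_+$ and $(|\hat\alpha_j|^2-1)_+$ are subharmonic and have small mean. So they are at most $C\epsilon+\Psi$ *everywhere* on $B_{r/2}$. Since $\hat\alpha_j(\hat\xi_j)=1$,
$$|\langle\cdot,\hat\xi_j\rangle-\hat\alpha_j|^2=|\hat\xi_j|^2+|\hat\alpha_j|^2-2\le C\epsilon+\Psi\qquad\text{on }B_{r/2}.$$
Choose $\epsilon$ small, and then $r$ small. ∎

## 5. The Gibbons–Hawking equation on transversal slices

### 5.1. Dimension reduction

Fix a small $\eta$ and an $\eta$-adapted triple. Pass to the cover of $M$ on which $\log w$ and $\log y$ are defined, and put
$$\zeta=\sigma\log\frac w{w(p)},\qquad\tau=\log\frac y{y(p)}+b\log\frac w{w(p)} .$$
Replace $(u,v)$ by $(e^{-b'\cdot\tau}u,\ e^{b'\cdot\tau}v)$. Then $uv=P$ still holds, $d\tau_j=\hat\alpha_j$, and $\partial_{\tau_j}=\hat\xi_j$.

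Choose the constant $\sigma\in[C^{-1},C]$ so that the volume form is $|e^k|^2$ times the product of the volume form of $Q$ and the Euclidean volume form in $(\zeta,\log u)$. We also write $Q(\tau)$ for the quadratic potential of $Q$.

A *slice* is a surface $\{\tau=\mathrm{const}\}$. Enlarge $\eta$ by a constant factor, and assume $\eta\ge T^{-1}$. On each slice, in the coordinates $(\zeta,\log u)$, we then have
$$1-\eta\le\det(4\phi_{a\bar b})\le1+\eta.\tag{5.1}$$

Let $\bar\phi$ be the average of $\phi$ under the circle action of $\xi$. Then $\bar\phi-\phi=O(e^{-cT})$ by Lemma 3.4. Let $z_\pm$ denote the positive and negative parts of $z\in\mathbb R$, and define the Legendre transform
$$K(\zeta,z,\tau)=\min_{uv=P}\big(\bar\phi-z_+\log|u|-z_-\log|v|\big).\tag{5.2}$$
Define $K^-$ in the same way with $\phi$ in place of $\bar\phi$. Then $K-K^-=O(e^{-cT})$.

**Lemma 5.1.** *There are $0<\delta'\ll\delta''$, depending on $\eta$, with the following property. For $|\zeta|,|z|,|\tau|\le\delta'T$, the set $\{uv=P,\ \max(|u|,|v|)\le e^{\delta''T}\}$ lies over $B_{\delta_\eta}$, and both minima over it are attained in its interior.*

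*Proof.* The inclusion follows from (3.1) and Lemma 3.2.

The last two coordinates of $G(q)$ vanish. So by Lemma 2.2, along this set $T^{-2}\phi=D(q,\mathcal F)+\mathrm{const}+o(1)$. On its boundary, $D(q,\mathcal F)\ge c(\delta'')>0$, and the other terms in (5.2) are at least $-\delta'\delta''T^2$.

Compare with the point $(u,v)=(1,P)$ if $z\ge0$, and with $(P,1)$ if $z\le0$. There the other terms vanish, and $D(q,\mathcal F)$ tends to zero with $\delta'$. ∎

All minima are taken over this set. At the minimizing orbit, $z$ equals the moment map $\partial_s\bar\phi$, where $s=\log|u|$. This moment map vanishes on $H$, and it is Lipschitz by Lemmas 3.3 and 3.4. Hence every point at distance $o(T)$ from $p$ lies on a minimizing orbit with $|\zeta|,|z|,|\tau|=o(T)$.

Put $\mathbf x=(\zeta,z)\in\mathbb R^3$, and let $\mathcal P=\{P=0,\ z=0\}$. This set is the image of $H$. It consists of $n+2$ parallel rows of points, each of period $2\pi\sigma$. We call these points *nuts*. Off $\mathcal P$, put
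$$V=1/\partial_s^2\bar\phi\ \ge c,\qquad W=\Delta_\zeta K .$$

**Lemma 5.2.** *On each slice, in the sense of distributions,*
$$K_{zz}=-V-\delta(z)\log|P|,\qquad\Delta V=-2\pi\delta_{\mathcal P}+\partial_z^2(V-W),\tag{5.3}$$
$$\begin{aligned}(1-\eta)K_{zz}+\Delta_\zeta K&\ge-(1-\eta)\delta(z)\log|P|,\\(1+\eta)K^-_{zz}+\Delta_\zeta K^-&\le-(1+\eta)\delta(z)\log|P|.\end{aligned}\tag{5.4}$$
*For every test function $\chi\ge0$,*
$$\int\chi|V-W|\le3\eta\int\chi V+Ce^{-cT}\|D^2\chi\|_{L^1}.\tag{5.5}$$
*In the directions of $\tau$,*
$$|\partial_\tau\bar\partial_\tau(K-Q)|\le C\eta,\quad|K_{\tau z}|\le C\eta\sqrt V,\quad|K_{\tau\bar\zeta}|\le C\eta\sqrt W,\quad\Delta_\tau K^-\le C.\tag{5.6}$$

*Proof.* The function $K$ is continuous, and it is smooth off $\{z=0\}$. Where $P\ne0$, the function $K+z_-\log|P|$ is the ordinary Legendre transform $\min_s(\bar\phi-zs)$, which is smooth across $z=0$. This gives the first identity in (5.3). The second follows from $\partial_z^2\Delta_\zeta K=\Delta_\zeta\partial_z^2K$.

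The complex Hessian of $K$ in $(\zeta,\tau)$ is the Schur complement of the $\log u$ entry in the complex Hessian of $\bar\phi$. In particular, on a slice $\det(4\bar\phi_{a\bar b})=W/V$. By (5.1) and the concavity of $\det^{1/2}$, we get $W\ge(1-\eta)V$. This is the first inequality in (5.4).

For the second, suppose that a smooth function $\psi$ touches $K^-+z_-\log|P|$ from below at a point where $P\ne0$. Then $\psi_{zz}<0$, and $\sup_z(\psi+z\log|u|)$ touches $\phi$ from below at a minimizing point. By (5.1), $\Delta_\zeta\psi\le-(1+\eta)\psi_{zz}$. So the inequality holds in the viscosity sense, and hence in the sense of distributions, off the lines $\{P=0\}$. These lines are polar, and both $K^-$ and the potential of the right-hand side are locally bounded. So the inequality extends across them.

Since $K-K^-=O(e^{-cT})$, the second inequality gives
$$\int\chi\,(W-(1+\eta)V)\le Ce^{-cT}\|D^2\chi\|_{L^1}.$$
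Combining this with $W\ge(1-\eta)V$ gives (5.5).

Adaptedness says that $dd^c\phi$ is within a factor $1\pm C\eta$ of a block diagonal form whose $\tau$-block is $Q$. This property passes to $\bar\phi$ and to Schur complements. With $K_{\tau z}=\bar\phi_{s\tau}/\bar\phi_{ss}$, it gives the first three bounds in (5.6). The last bound holds because $K^-$ is a minimum of functions with $\Delta_\tau\le C$. ∎

### 5.2. Averages of the potential

Fix a radial bump function $\psi\ge0$ of integral one, supported in the unit ball of $\mathbb R^3$ and positive near the origin. Put $\psi_r=r^{-3}\psi(\cdot/r)$. On the slice through $p$, define
$$a(r)=\int V\psi_r,\qquad\rho(r)=r\sqrt{a(r)},\qquad c_\psi=\int\frac{\psi}{2|\mathbf x|},\qquad\kappa=\frac{n+2}{2\pi\sigma}.$$
The same definitions apply with any other point of $H$ in the chart as center.

**Lemma 5.3.** *For $T^{-3}\le r\le\delta'T/10$, the measure $V\,d\mathbf x$ is uniformly doubling on balls of radius $r$ centered at the nut. Moreover,*
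$$a(r/2)=(1+O(\eta))\,a(r)+J(r).\tag{5.7}$$
*Here $J(r)\ge c$ for all $r$, and*
$$J(r)=c_\psi/r\ \text{ for }r\le c,\qquad J(r)=\kappa\log2+O(1/r)\ \text{ for }r\ge c.$$
*The estimate (5.7) uses adaptedness only on $\{|\mathbf x|\le10r\}$ in this slice.*

*Proof.* The doubling argument is the classical one for adjoint equations [FS]. Put
$$\chi=(1-|\mathbf x|^2/R^2)_+^{32},\qquad\chi'=R^{-2}(1-|\mathbf x|^2/R^2)_+^{30}.$$
Then $|D^2\chi|\le C\chi'$, and $\Delta\chi\ge\chi'$ for $|\mathbf x|\ge R/4$.

By (5.3) and (5.5), $\int V\Delta\chi\le C\eta\int\chi'V$. The exponentially small term has been absorbed using $V\ge c$. For small $\eta$ this gives
$$\int_{|\mathbf x|<R/2}V\le C\int_{|\mathbf x|<R/4}V .$$

Next let $\chi_r\ge0$ be the compactly supported solution of $\Delta\chi_r=\psi_r-\psi_{r/2}$. Test (5.3) against $\chi_r$, and use (5.5) and doubling. This gives (5.7), with $J(r)=2\pi\sum_{\mathcal P}\chi_r$.

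For small $r$ only the central nut contributes, and $2\pi\chi_r(0)=c_\psi/r$. For large $r$ the sum is a Riemann sum along $n+2$ rows. The integral of $\chi_r$ along a line through the origin is $(2\pi)^{-1}\log2$. This gives the formula for $J$. ∎

Since $|K|\le C_\eta T^2$, (5.3) gives $a(\delta'T/10)\le C_\eta$. Iterating (5.7), we obtain
$$c/r\le a(r)\le C_\eta(T/r)^{1/4}+C/r.\tag{5.8}$$
In particular, $\rho(r)=o(T)$ when $r=o(T)$.

### 5.3. Geometries at regularity scales

Let $T^{-2}\le r_i=o(T)$, and write $a_i=a(r_i)$ and $\rho_i=\rho(r_i)$. Suppose that the triples are $\eta_i$-adapted on
$$\{|\mathbf x|\le\Lambda_ir_i,\ |\tau|\le\Lambda_i\rho_i\},\qquad\text{where }\eta_i\to0,\ \Lambda_i\to\infty .$$
For any given $r_i$, this can be arranged by Proposition 4.1, letting $\eta_i\to0$ slowly.

**Proposition 5.4.** *We have $a_i\to\infty$. Along a subsequence, $(a_ir_i)^{-1}\to\mu\in[0,\infty)$ and*
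$$a_i^{-1}V(r_i\mathbf x)\to V_\infty=\lambda+\frac\mu{2|\mathbf x|}\quad\text{weakly},\qquad\lambda+c_\psi\mu=1,\quad\lambda\ge0 .$$

1. *Suppose $\mu=0$. Over compact sets in $(\mathbf x/r_i,\tau/\rho_i)$ which avoid the limit of $\mathcal P/r_i$, the metrics $\rho_i^{-2}g$ converge smoothly on local covers to a flat metric. In the limit, $(\mathbf x/r_i,\tau/\rho_i)$ is a linear Riemannian submersion onto $\mathbb R^3\times(\mathbb C^m,Q)$. The orbits have length $(2\pi+o(1))a_i^{-1/2}$ in the metric $g$.*

2. *Suppose $\mu>0$. Then $(X_t,\rho_i^{-2}g,p)$ converges smoothly, together with the circle action, to the product of $\mathbb C^m$ with the Gibbons–Hawking metric of $V_\infty$ on $\mathbb C^2$.*

*Proof.* **Step 1. The limit of $V$.** By (5.7), $a(r/2)\ge(1-C\eta_i)a(r)+c$ over an unbounded number of dyadic steps. Hence $a_i\to\infty$. By (5.8), $\mu$ is finite.

Rescale $\mathbf x$ by $r_i$, $\tau$ by $\rho_i$, the potentials by $\rho_i^2$, and $V,W$ by $a_i$. By doubling, $V$ has a weak limit $V_\infty\ge0$ on the central slice. By (5.5), $W$ has the same limit.

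The rescaled source is $(a_ir_i)^{-1}\delta_{\mathcal P/r_i}$. It tends to zero if $r_i\ge c$, and to $\mu\delta_0$ if $r_i\to0$. So $\Delta V_\infty=-2\pi\mu\delta_0$ on $\mathbb R^3$. A non-negative solution must have the stated form.

By (5.6),
$$\Big|\partial_\tau\int\chi^2V\Big|=\Big|\int\partial_z(\chi^2)K_{\tau z}\Big|\le C\eta_i\Big(\int\chi^2V\Big)^{1/2}.$$
So $V$ and $W$ have the same limit on all slices with $\tau$ bounded.

**Step 2. Uniform convergence of $K$.** There are constants $e_i$ such that $(a_ir_i)^{-1}\log|P|-2e_i\to\mu\log|\zeta|$ in $L^3_{loc}$. Put
$$K_\infty=\lambda\Big(\frac{|\zeta|^2}4-\frac{z^2}2\Big)+\frac\mu2\Big(|\mathbf x|-|z|\log(|\mathbf x|+|z|)\Big)+Q(\tau),$$
and let $E_i=K+e_i|z|-K_\infty$.

By Step 1 and (5.6), the following derivatives of $E_i$ are measures of locally bounded mass which tend weakly to zero: $\partial_z^2E_i$, $\partial_z\partial_\tau E_i$, and the complex Hessian in $(\zeta,\tau)$. In particular this holds for the full Laplacian. So locally $E_i$ is a harmonic function plus a term tending to zero in $L^1$.

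The listed derivatives of the harmonic part tend to zero smoothly. Up to $o(1)$, the harmonic part is therefore $h_0(\zeta,\tau)+zh_1(\zeta)$, with $h_0$ and $h_1$ pluriharmonic.

We remove $h_0$ by changing the potential. We remove $zh_1$ and $e_i|z|$ by multiplying $u$ and $v$ by nowhere vanishing holomorphic functions of $\zeta$ with constant product. After these changes, $K\to K_\infty$ in $L^1_{loc}$.

By (5.4) and (5.6), $K$ is a subsolution and $K^-$ is a supersolution of constant coefficient, uniformly elliptic equations in all the variables. The right-hand sides have equicontinuous potentials, and $K-K^-\to0$ uniformly. The mean value inequalities then show that $K\to K_\infty$ locally uniformly.

**Step 3. Smooth convergence.** Inverting (5.2), the rescaled potential is
$$\sup_z\Big(K+\frac{z_+\log|u|+z_-\log|v|}{a_ir_i}\Big)+o(1).$$
The expression in parentheses is concave in $z$, and its limit is strictly concave. So the maximizing $z$ stays in a compact set, and the potentials converge locally uniformly.

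If $\mu=0$, use $\upsilon=(a_ir_i)^{-1}\log u$ as fiber coordinate where $z>0$, and $-(a_ir_i)^{-1}\log v$ where $z<0$. Near $z=0$ and away from the nuts, the real parts of the two differ by $o(1)$, and either may be used. The limit potential is
$$\tfrac14|\zeta|^2+\tfrac12(\mathrm{Re}\,\upsilon)^2+Q(\tau).$$

If $\mu>0$, then $r_i\to0$. The normalized functions $(u,v,\tau)$ are coordinates on domains exhausting $\mathbb C^n$. The limit is the smooth potential of the Gibbons–Hawking metric of $V_\infty$, plus $Q$; see [Le] and [SZ, §2.3].

In both cases Savin's theorem gives smooth convergence. In the second case $\rho_i\to0$, while every non-trivial deck transformation moves points by at least $c$, by Lemma 3.3. So the convergence descends to $X_t$. ∎

Proposition 5.4 applies to every sequence of scales and centers. Its conclusions therefore hold uniformly over them.

**Corollary 5.5.** *Let $d(x,p)=o(T)$. Suppose the nearest nut $p'$ on the slice of $x$ satisfies $|\mathbf x(x)-\mathbf x(p')|\le r$, where $T^{-2}\le r=o(T)$. Then $d(x,p')\le C\rho(r)$, with $\rho$ centered at $p'$. Moreover $|\xi|(x)=o(1)$.*

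*Proof.* The form of $V_\infty$ gives $a(r/2)\le(2+o(1))a(r)$. Hence $\rho(r/2)\le\frac34\rho(r)$.

Join $x$ to $p'$ by lifting the radial segment in $\mathbb R^3$. Along this segment $p'$ remains the nearest nut. So the part at distance comparable to $r'$ from $p'$ has length at most $C\rho(r')$. At the scale $T^{-2}$ we are in case (2) by (5.8), which covers the last part. Summing proves the first claim.

For the second, apply Proposition 5.4 at the scale $\max(T^{-2},|\mathbf x(x)-\mathbf x(p')|)$. It gives $|\xi|^2(x)\le C/a_i\to0$. ∎

## 6. Proof of the main theorems

### 6.1. Decay of the splitting error

By Corollary 5.5 and Lemma 3.3, $\xi$ and $\beta$ are $o(1)$ on every ball $B(p,o(T))$. So we may now take $b=b'=0$. This choice is $o(1)$-adapted on such balls, with $Q$ equal to the limit of the Gram matrices of $(\xi_j)$ at $p_i$.

In this subsection, $z$ denotes the function $\partial_s\phi$. By Lemma 3.4, it differs from the moment map of $\bar\phi$ by $O(e^{-cT})$. Define subsets of $M$ by
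$$\mathcal N(r)=\{|(\mathrm{Re}\,\zeta,z)|<r,\ |\mathrm{Re}\,\tau|<\rho(r)\}.$$

**Proposition 6.1.** *There are $\gamma,\delta_1>0$ and triples $(b,b',Q)$, with $|b|+|b'|\le C$, which are $C(r/T)^\gamma$-adapted on $\mathcal N(r)$ for all $1\le r\le\delta_1T$.*

*Proof.* Let $h=\partial\phi/\partial\,\mathrm{Re}\,\tau_j$. Let $\mathcal L$ be the space of affine functions of $(\mathrm{Re}\,\zeta,z,\mathrm{Re}\,\tau)$. By (3.3), $h$ and these coordinate functions are harmonic up to $O(e^{-cT})$. Put
$$e(r)=\rho(r)^{-1}\inf_{L\in\mathcal L}\sup_{\mathcal N(r)}|h-L| .$$

We first record a consequence of Proposition 5.4(1) for $1\ll r\ll T$. A path from $\mathcal N(r/2)$ which leaves $\mathcal N(r)$ has length at least $c\rho(r)$. Indeed, either it changes $\mathrm{Re}\,\tau$ by $c\rho(r)$, or it crosses an annulus on which the metric converges. So the gradient estimate applies on $\mathcal N(r/2)$ at the scale $\rho(r)$. In particular,
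$$|\nabla\mathrm{Re}\,\zeta|+|\nabla z|\le Ca(r)^{-1/2}\qquad\text{on }\mathcal N(r/2).\tag{6.1}$$

We claim that there are $\theta,\delta_1,\Lambda>0$ such that
$$e(\theta r)\le\tfrac12e(r)+e^{-cT}\qquad\text{for }\Lambda\le r\le\delta_1T.\tag{6.2}$$
Fix a small $\theta$, and suppose that (6.2) fails along scales $1\ll r_i\ll T$. Normalize $h-L$, for a minimizing $L$, to have supremum one on $\mathcal N(r_i)$. Its rescaled Laplacian tends to zero.

By Proposition 5.4(1), it converges to a bounded harmonic function away from the codimension two set $\{\mathrm{Re}\,\zeta=z=0\}$. The limit depends only on $(\mathrm{Re}\,\zeta,z,\mathrm{Re}\,\tau)$, because all angular periods tend to zero. It extends harmonically across the codimension two set. So it is within $C\theta^2$ of an affine function on the region of size $2\theta$.

It remains to control the thin tube $\{|(\mathrm{Re}\,\zeta,z)|<\vartheta r_i\}$. By Corollary 5.5, each of its points is within $C\vartheta^{1/3}\rho(r_i)$ of a point outside it. The gradient estimate extends the approximation to the tube, on letting $\vartheta\to0$. Since $\rho(\theta r_i)/\rho(r_i)\to\theta$, we get $e(\theta r_i)\le C\theta\,e(r_i)$. This is a contradiction, so (6.2) holds.

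Since $|h|\le CT$, iterating (6.2) gives $e(r)\le C(r/T)^\gamma$ for some $\gamma\in(0,1)$. Let $L_r$ be a minimizer. Then $|\nabla(h-L_r)|\le C(r/T)^\gamma$ on $\mathcal N(r/2)$.

Compare $L_r$ with $L_{\theta r}$. Their coefficients of $\mathrm{Re}\,\tau$ differ by at most $C(r/T)^\gamma$. Their coefficients of $\mathrm{Re}\,\zeta$ and $z$ differ by at most $Ca(r)^{1/2}(r/T)^\gamma$.

After decreasing $\delta_1$ and increasing $\Lambda$, Proposition 5.4 gives $a(r')\le C(r/r')^\gamma a(r)$ for $\Lambda\le r'\le r\le\delta_1T$. So these differences form a geometric series. Let $L$ be the minimizer at the last scale, which is comparable to $\Lambda$. Its linear coefficients are bounded. By (6.1),
$$|\nabla(h-L)|\le C(r/T)^\gamma\qquad\text{on }\mathcal N(r/2),\quad\Lambda\le r\le\delta_1T .$$

By Lemma 3.4, $\iota_{\xi_j}\omega=\sqrt{-1}\,\bar\partial h$ and $\iota_\xi\omega=\sqrt{-1}\,\bar\partial z$, up to $O(e^{-cT})$. So there are bounded constants with
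$$\langle\cdot,\xi_j+b_j'\xi\rangle=\sum_lQ_{jl}\alpha_l+b_j''\beta+O((r/T)^\gamma).$$
Evaluating on $\hat\xi_l$ shows that $(Q_{jl})$ agrees, up to the same error, with the Gram matrix of $(\hat\xi_j)$. This Gram matrix is bounded below. Take $b=Q^{-1}b''$, replace $Q$ by its Hermitian part, and decrease $\delta_1$. ∎

### 6.2. Proof of Theorem 1.2

Use the triple of Proposition 6.1. On the slice through $p$, the ball $\{|\mathbf x|\le10r\}$ lies in $\mathcal N(Cr)$. So for $r\ge1$, (5.7) becomes
$$a(r/2)=\big(1+O((r/T)^\gamma)\big)a(r)+\kappa\log2+O(1/r).$$
The error terms are summable over dyadic scales, and $a(cT)\le C$. For $r\le1$, (5.7) holds with $\eta=CT^{-\gamma}$. Therefore
$$a(r)=\begin{cases}\kappa\log(T/r)+O(1),&1\le r\le cT,\\(1+o(1))\,(c_\psi/r+\kappa\log T),&T^{-2}\le r\le1.\end{cases}\tag{6.3}$$

Along our subsequence $\sigma$ converges, and hence so does $\kappa$. The limit is the same for all centers within $o(T)$ of $p$, since $Q$ is.

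Take $r_i=(\kappa\log T)^{-1}$ in Proposition 5.4. By (6.3), $V(r_i\mathbf x)/(\kappa\log T)\to1+\frac1{2|\mathbf x|}$. Case (2) of that proposition gives item (1).

For item (2), use the circle action of $\xi$ and the map $\mathbf x$, with $\zeta$ taken modulo $2\pi\sqrt{-1}\sigma$. Center at the nut nearest to $x_i$ on its slice, and apply Proposition 5.4 at the scale $\max(r_i,T^{-2})$. Together with (6.3), this gives (1.1).

For item (3), suppose $d(x_i,H)^2\log T\to\infty$. If $r_i\log T$ were bounded along a subsequence, Corollary 5.5 and (6.3) would give $d(x_i,H)^2\le C/\log T$. So $r_i\log T\to\infty$, and hence $\mu=0$. Proposition 5.4(1) and Corollary 5.5 now give
$$d(x_i,H)^2|\mathrm{Rm}|(x_i)\le C\rho_i^2|\mathrm{Rm}|(x_i)\to0 .$$
At all other points, item (1) applies with a nearby point of $H$ as center. This gives the two-sided bound on $\sup|\mathrm{Rm}|$. ∎

### 6.3. Proof of Theorem 1.3

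Each of the $\binom{n+2}2$ pieces of $H$ is a codimension two linear section of $X_t$. Also $c_2(X_t)=\binom{n+2}2c_1(\mathcal O(1))^2$. Hence
$$\frac1{8\pi^2}\int_{X_t}|\mathrm{Rm}|^2=\mathrm{Vol}(H)=\binom{n+2}2\frac{(n+2)(2\pi T)^m}{m!}.$$

The set $\Gamma^\circ$ has $\binom{n+2}2\binom n2$ components. The map $G$ sends the component containing $q$ onto the polytope
$$\{\nu_0=\nu_1>\nu_j>0=\nu_n=\nu_{n+1}\ \text{ for }2\le j\le n-1\}\subset\Sigma^\vee .$$
Give this polytope the measure $d\nu=d\nu_2\cdots d\nu_{n-1}$, and do likewise for the other components. Define
$$\mathfrak m=(n+2)(2\pi)^m\,(G^{-1})_*d\nu.\tag{6.4}$$

To compute its mass, order the $\nu_j$ and use the differences $d_j=\nu_j-\nu_{j+1}$ as coordinates. Each of the $m!$ orderings gives the simplex $\{d_j>0,\ \sum_{j=2}^{n-1}(j+1)d_j<1\}$. So the polytope has volume $2/n!$. It follows that the total mass of $\mathfrak m$ is exactly $T^{-m}\mathrm{Vol}(H)$.

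Let $O$ be a small open set with compact closure in $\Gamma^\circ$, near $q$. Over $O$, the variety $H$ consists of $n+2$ sheets with coordinates $y$. On each sheet, $T^{-2}\phi$ converges uniformly to the convex function $x\mapsto\Phi(0,0,x,-\infty,-\infty)$. The gradient of this function is $(G_2,\dots,G_{n-1})$. By the continuity of the Monge–Ampère operator under uniform limits,
$$\liminf_{t\to0}T^{-m}\,\mathrm{Vol}(H\cap\mathcal F^{-1}(O))\ge\mathfrak m(O).$$

The convergence in Theorem 1.2(1) is uniform over this part of $H$, with $\kappa$ bounded above and below, since it holds along a subsequence of every sequence. Under this convergence, the map $\log y$, suitably rescaled, tends to the projection onto $\mathbb C^m$. The Taub–NUT space has $\int|\mathrm{Rm}|^2=8\pi^2$.

Now integrate over the fibers of $y$. For each open neighborhood $O'$ of $O$ in $\Sigma$, we obtain
$$\liminf_{t\to0}\frac{T^{-m}}{8\pi^2}\int_{\mathcal F^{-1}(O')\cap\{d(\cdot,H)<\Lambda/\sqrt{\log T}\}}|\mathrm{Rm}|^2\ \ge\ (1-\epsilon(\Lambda))\,\mathfrak m(O),$$
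where $\epsilon(\Lambda)\to0$ as $\Lambda\to\infty$.

Finitely many such sets with disjoint closures exhaust $\mathfrak m$ up to an arbitrarily small error. Since the total masses agree, no energy is left elsewhere. Both assertions follow. ∎

## 7. Extensions and conjectures

The following points are not proved here.

**(1)** The arguments of Sections 3–5 use the family only through the local equation $uv=P(w)$, the bounds on volume and diameter, and the uniform convergence of the potential to a strictly convex limit. We expect Theorem 1.2 to hold for other toric degenerations once the analogue of Theorem 2.1 is known.

**(2)** At the lower strata of $\Gamma$, the transversal model has complex dimension at least three. The reduced equation then remains non-linear after the tangential directions are split off, so Section 5 does not apply. We conjecture that for the quintic the metrics near the vertices are modeled on the positive and negative vertex metrics of [Li1]. In particular, the Taub–NUT type metric on $\mathbb C^3$ constructed there should occur as a bubble.

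**(3)** We do not construct special Lagrangian fibrations across the necks. The exponentially accurate circle symmetry of Lemma 3.4 may be a useful starting point for this problem.
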